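\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Serve}{\mathrm{Serve}}
\renewcommand{\epsilon}{\varepsilon}
\newtcolorbox{AlgBox}[1]{colframe=black!15,colback=white,coltitle=black,title={#1}}

\title{The Submodular Santa Claus Problem\\ without Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the Submodular Santa Claus problem, indivisible resources are divided among players with monotone submodular valuations, and the smallest value of a player is to be made as large as possible.

Bamas, Morell, and Rohwedder [SODA'25] proved that the problem has an $n^\epsilon$-approximation in time $n^{O(1/\epsilon)}$ and a polylogarithmic approximation in time $n^{O(\log n/\log\log n)}$. Their proof solves and rounds a linear program with exponentially many variables and constraints. We give a short and elementary proof of their theorem. It also makes the algorithm deterministic and lowers the polylogarithmic ratio to $O(\log n)$.

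The algorithm is a recursive greedy procedure that doubles the weight of a resource whenever a player requests it. Its only subroutines are shortest paths and bipartite matching.
\end{abstract}

\section{Introduction}

One way to judge the fairness of an allocation is to look only at the player who is worst off. Optimizing this measure over indivisible resources is known as max-min fair allocation, or the Santa Claus problem. When the players have unrelated valuations, the best known guarantees come from long reductions followed by the rounding of large linear programs. This paper shows that a greedy algorithm suffices.

\paragraph{Problem setting.}
Let $P$ be a set of players, $R$ a set of resources, both non-empty, and $n=|P|+|R|$. Each player $p$ has a valuation $f_p:2^R\to\mathbb R_{\ge0}$, accessed by value queries. We write
\[
 f_p(r\mid S)=f_p(S\cup\{r\})-f_p(S)\ .
\]
The valuations are normalized, monotone, and submodular. That is, $f_p(\emptyset)=0$, and $f_p(r\mid S)\ge f_p(r\mid S')\ge0$ whenever $S\subseteq S'$. An allocation gives disjoint sets $A_p\subseteq R$ to the players, and its value is $\min_p f_p(A_p)$. By monotonicity, leftover resources can be handed out arbitrarily. The largest possible value is $\OPT$. All logarithms have base $2$.

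For additive valuations, Chakrabarty, Chuzhoy, and Khanna~\cite{CCK} obtained the ratio $n^\epsilon$ in polynomial time and a polylogarithmic ratio in quasi-polynomial time. Ratios below $2$ are NP-hard to achieve~\cite{BD}. For submodular valuations, a reduction of Goemans, Harvey, Iwata, and Mirrokni~\cite{GHIM} led to the ratio $O(n^{1/2+\epsilon})$, until Bamas, Morell, and Rohwedder~\cite{BMR} matched both additive guarantees.

The proof in~\cite{BMR} passes through canonical instances to a sequence of multi-level flow problems. Each of these is relaxed to a recursively defined linear program. That program is solved by Dantzig--Wolfe decomposition, nested runs of the ellipsoid method, and continuous greedy, and is then rounded randomly level by level. Bamas, Li, and Rohwedder~\cite{BLR} later rederived the additive result from a general theorem on rounding linear programs over dynamic programs, using a lighter version of the reductions in~\cite{CCK,BMR}. For submodular valuations we know of no proof other than~\cite{BMR}.

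\paragraph{Contribution and outline.}
We prove the main theorem of~\cite{BMR} in the following stronger form.

\begin{theorem}\label{thm:main}
For every integer $\gamma\ge32\log n$, the Submodular Santa Claus problem has a deterministic $2\gamma$-approximation algorithm with running time $n^{O(1+\log n/\log\gamma)}$. In particular, it has an $O(\log n)$-approximation in time $n^{O(\log n/\log\log n)}$ and, for every constant $0<\epsilon\le1$, an $n^\epsilon$-approximation in time $n^{O(1/\epsilon)}$.
\end{theorem}

We are not aware of an earlier $O(\log n)$-approximation in quasi-polynomial time, even for additive valuations. The proof uses only Hall's theorem and textbook algorithms for matchings and shortest paths. It has three steps.
\begin{enumerate}
 \item We match as many players as possible to single valuable resources and handle the remaining players one at a time (Section~\ref{sec:reduction}).
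 \item To handle one player, we request resources greedily and compensate their owners recursively. Exponential weights ensure that no resource is requested more than $2\log n$ times (Section~\ref{sec:serve}).
 \item We resolve all competing requests with one bipartite matching (Section~\ref{sec:rounding}).
\end{enumerate}
The key is the second step. A call of the procedure has a budget $B$ by which it may raise the total weight, and we compare it with a part of the optimum that weighs at most $B$. This part weighs at most $2B$ throughout the call, whatever the recursion does. The greedy rule pays for this constant factor by stopping at a constant fraction of the optimal value, so no loss accumulates between levels. Moreover, the budget shrinks by a factor $\gamma/3$ per level. This bounds the depth without layering the instance or pruning the optimum.

\paragraph{Further related work.}
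Several ingredients are borrowed. The distinction between big and small resources is standard, see Bansal and Sviridenko~\cite{BS}. Viewing the optimum as a forest of reassignments, and allowing congestion that is removed later, come from~\cite{BCG,CCK} and are also the basis of~\cite{BMR}. Recursive greedy algorithms are known for directed Steiner tree~\cite{Charikar} and submodular orienteering~\cite{CP}. Exponential weights are a classical way to control congestion~\cite{Aspnes}. In particular, Krysta and V\"ocking~\cite{KV} double prices to sell each item only logarithmically often. The reachable set in Section~\ref{sec:reduction} is that of the Dulmage--Mendelsohn decomposition~\cite{DM}. Our last step is the rounding of Shmoys and Tardos~\cite{ST}, applied to marginal values, which~\cite{BMR} also uses to linearize valuations. What we believe to be new is the budgeted recursion, and the order of augmentations that lets us round only once.

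Better ratios are known in special cases. These include identical valuations~\cite{Boehmer}, restricted assignment~\cite{BGR}, and max-min degree arborescence~\cite{BR}. The last of these papers also reduces many roots to one, by a local search. Chen, Feng, Hu, Li, and Zhang~\cite{Chen} recently gave a polynomial-time $O(\sqrt{|P|})$-approximation, which is incomparable to Theorem~\ref{thm:main}.

\section{Algorithmic framework}

This section defines the objects that the algorithm maintains and states what each of the three steps achieves. Fix an integer $\gamma\ge32\log n\ge32$. After scaling, our task will be to find an allocation of value $1/\gamma$ when $\OPT\ge1$. A resource $r$ is \emph{big} for a player $p$ if $f_p(\{r\})\ge1/\gamma$, and \emph{small} for $p$ otherwise.

\subsection{Relaxed solutions}

A \emph{state} has two parts.
\begin{itemize}
 \item A maximum matching $M$ in the bipartite graph that joins each player to its big resources. If $q$ is matched to $r$, we call $q$ the \emph{owner} of $r$.
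 \item A multiset of \emph{requests} $(p,r)\in P\times R$. A request $(p,r)$ is \emph{big} if $r$ is big for $p$. The \emph{congestion} $c(r)$ is the number of requests for $r$. Requests are always counted with multiplicity.
\end{itemize}
Let $R_p$ be the set of resources that $p$ has requested and that are small for $p$. Player $p$ is \emph{served} if $f_p(R_p)\ge1/8$. A player that is neither matched nor served is \emph{open}.

An owner whose resource is requested needs compensation. We call a state \emph{balanced} if, for every resource $r$ that has an owner,
\[
 \text{the owner of $r$ is served or has made at least $c(r)$ big requests.}
\]
A \emph{relaxed solution} is a balanced state without open players. Its congestion is $\max_r c(r)$.

\begin{theorem}\label{thm:relaxed}
There is a deterministic algorithm with running time $n^{O(1+\log n/\log\gamma)}$ that either finds a relaxed solution of congestion at most $2\log n$ or correctly reports that $\OPT<1$.
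\end{theorem}

\begin{theorem}\label{thm:rounding}
A relaxed solution of congestion at most $2\log n$ can be turned into an allocation of value at least $1/\gamma$ in deterministic polynomial time.
\end{theorem}

Given these results, it only remains to guess the scale.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\OPT>0$, since otherwise any allocation will do. Take a player $p$ of minimum value in an optimal allocation, and let $r$ be the resource in its bundle that maximizes $f_p(\{r\})$. Then $f_p(\{r\})\le\OPT\le n f_p(\{r\})$. Hence one of the polynomially many positive numbers $\eta=2^if_p(\{r\})$, with $p\in P$, $r\in R$, and integer $0\le i\le\log n$, satisfies $\OPT/2<\eta\le\OPT$. For each such candidate $\eta$ we apply Theorems~\ref{thm:relaxed} and~\ref{thm:rounding} to the valuations divided by $\eta$. The best allocation found has value at least $\OPT/(2\gamma)$.

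The two special cases are $\gamma=\lceil32\log n\rceil$ and $\gamma=\lfloor n^\epsilon/2\rfloor$. The second choice is admissible unless $n$ is bounded by a constant depending on $\epsilon$, in which case we enumerate all allocations.
\end{proof}

\subsection{The single-player problem}

The basic operation is to serve one more player at a low cost. We measure cost with the \emph{weights}
\[
 w(r)=2^{c(r)}\ ,\qquad W=\sum_{r\in R}w(r)\ .
\]
The weight of a set or a path is the sum of the weights of its resources. A new request for $r$ doubles its weight, so it raises $W$ by the previous value of $w(r)$.

\paragraph{The exchange graph.}
The directed graph $G$ on $P\cup R$ has an arc from each player to each of its big resources, and an arc from each resource to its owner, if there is one.

\paragraph{The optimal forest.}
This object is used only in the analysis, and only if $\OPT\ge1$. Fix disjoint bundles $O_p$ with $f_p(O_p)\ge1$ for all $p$. Call $p$ \emph{light} if all resources in $O_p$ are small for $p$. Draw an arc from each player $p$ to each resource of $O_p$, and from each resource to its owner in $M$, if there is one. Every vertex has in-degree at most $1$, and unmatched players have in-degree $0$. Thus the vertices reachable from the unmatched players form vertex-disjoint trees rooted at these players. We call them the \emph{optimal forest} of $M$.

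For a vertex $v$ of the forest, let $T(v)$ be the set of resources in the subtree rooted at $v$. Note that $r\in T(r)$ for a resource $r$, and that for a player $p$ the set $T(p)$ is the disjoint union of the sets $T(r)$, $r\in O_p$.

\begin{lemma}\label{lem:serve}
Suppose we are given a state, a set $Z\subseteq R$ of forbidden resources, a player $p$, and a budget $0<B\le n^2$. There is a deterministic procedure $\Serve(p,B)$ with running time $n^{O(1+\log n/\log\gamma)}$ that either succeeds, or fails and leaves the state unchanged. It has the following properties.
\begin{enumerate}
 \item[(i)] A successful call changes the state only by adding requests for resources outside $Z$. Afterwards $p$ is served, $W$ has grown by at most $B$, and the state is balanced if it was balanced before.
 \item[(ii)] The call succeeds if $\OPT\ge1$ and $p$ is a light player in the optimal forest with $T(p)\cap Z=\emptyset$ and $w(T(p))\le B$.
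\end{enumerate}
\end{lemma}

\section{Reduction to the single-player problem}\label{sec:reduction}

We first derive Theorem~\ref{thm:relaxed} from Lemma~\ref{lem:serve}. The algorithm starts with any maximum matching and no requests, which is a balanced state. It repeats the following phase while there are open players.

\begin{AlgBox}{One phase, starting with $d\ge1$ open players}
\begin{enumerate}
 \item Let $X$ be the set of players and $Z$ the set of resources that are reachable in $G$ from the open players. The set $X$ includes the open players.
 \item With $Z$ forbidden, call $\Serve(p,W/d)$ for the players $p\in X$ in turn, until a call succeeds. If none does, report that $\OPT<1$ and stop.
 \item Let $p$ be the successful player. Take a simple path $q_0,r_1,q_1,\dots,r_k,q_k=p$ in $G$, possibly with $k=0$, where $q_0$ was open in Step~1. For $i=1,\dots,k$, make $q_{i-1}$ the owner of $r_i$ in place of $q_i$.
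\end{enumerate}
\end{AlgBox}

\begin{proof}[Proof of Theorem~\ref{thm:relaxed}]
Step~3 preserves the size of $M$, so $M$ remains a maximum matching. The only player that can become unmatched is $p$, who is served. Hence no player becomes open, and $q_0$ is no longer open.

\paragraph{Congestion and running time.}
Each value of $d$ occurs in at most one phase, and that phase multiplies $W$ by at most $1+1/d$. Initially $W=|R|$, so before and after every phase
\[
 W\le|R|\prod_{d=1}^{|P|}\Bigl(1+\frac1d\Bigr)=|R|\,(|P|+1)\le n^2\ .
\]
Since $2^{c(r)}\le W$, the congestion is at most $2\log n$. Step~2 makes at most $n^2$ calls over all phases, each with budget at most $n^2$. This gives the running time.

\paragraph{Balance.}
No arc of $G$ leaves $X\cup Z$. This remains true after Step~3, whose new arcs have both ends in $X\cup Z$. The remaining open players lie in $X$, so the set $Z$ can only shrink from one phase to the next. All requests are made outside the current set $Z$, and therefore $c(r)=0$ for every $r\in Z$. Thus Step~3 changes only the owners of resources with congestion $0$, which preserves balance. Step~2 preserves balance by Lemma~\ref{lem:serve}(i). When no open player is left, we have a relaxed solution.

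\paragraph{Existence of a successful call.}
Assume $\OPT\ge1$ and consider the start of a phase. Every resource in $Z$ has an owner, since otherwise a path to it from an open player would augment $M$. This owner lies in $X$.

The $d$ open players are roots of disjoint trees in the optimal forest, so one of them, say $u$, has $w(T(u))\le W/d$. The tree of $u$ contains a player of $X$, namely $u$. Let $p$ be a deepest player of $X$ in this tree. Then $T(p)\cap Z=\emptyset$, because the owner of a resource in $T(p)\cap Z$ would be a deeper player of $X$. All big resources of $p$ lie in $Z$, while $O_p\subseteq T(p)$, so $p$ is light. Finally, $w(T(p))\le w(T(u))\le W/d$. By Lemma~\ref{lem:serve}(ii), the call for $p$ succeeds unless an earlier call already has.
\end{proof}

\section{Solving the single-player problem}\label{sec:serve}

We now prove Lemma~\ref{lem:serve}. The matching $M$ and the set $Z$ are fixed in this section, and so are $G$ and the optimal forest.

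Player $p$ collects small resources one by one. When $p$ requests $r$, the owner of $r$ may request another big resource, whose owner may do the same, and so on along a path in $G$. If the last resource on the path has an owner, that owner is served recursively. The budget for all this is proportional to the marginal value of $r$.

\begin{AlgBox}{The procedure $\Serve(p,B)$}
Set $S=\emptyset$. While $f_p(S)<1/8$, perform the following iteration.

\medskip
Go through the pairs $(r,r')$ of resources, where $r\notin S$ is small for $p$ and $r'=r$ is allowed. For each pair run the following \emph{trial} with $b=3B\cdot f_p(r\mid S)$.
\begin{enumerate}
 \item Find a path $\pi$ of minimum weight from $r$ to $r'$ in $G$ that contains no resource of $Z$. If there is no such path, or if $w(\pi)>b$, the trial fails.
 \item Let $p$ request $r$, and let each player on $\pi$ request the next resource on $\pi$.
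 \item If $r'$ has an owner $q$, call $\Serve(q,b)$. If this call fails, undo Step~2; the trial fails.
\end{enumerate}
At the first trial that does not fail, add $r$ to $S$ and end the iteration. If all trials fail, remove all requests added during this call and \textbf{fail}.

\medskip
Once $f_p(S)\ge1/8$, \textbf{succeed}.
\end{AlgBox}

The path $\pi$ is simple because weights are positive. Hence Step~2 adds exactly one request for each resource on $\pi$, and it raises $W$ by the value $w(\pi)$ computed in Step~1.

\begin{proof}[Proof of Lemma~\ref{lem:serve}]
By construction, a failed call or trial leaves the state unchanged, and no resource of $Z$ is requested. After a successful call $S\subseteq R_p$, so $p$ is served. We verify the remaining claims in turn.

\paragraph{Running time.}
Since $r$ is small for $p$, we have $f_p(r\mid S)<1/\gamma$. A recursive call therefore has a budget $b$ with
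\[
 1\le w(\pi)\le b\le 3B/\gamma\ .
\]
Starting from $B\le n^2$, the recursion has depth at most $2\log n/\log(\gamma/3)\le4\log n/\log\gamma$. A call has at most $n$ iterations with at most $n^2$ trials each. The running time follows.

\paragraph{Growth of the weights.}
We claim that during any call with budget $B$,
\begin{equation}\label{eq:growth}
 \text{$W$ never exceeds its value at the start of the call by more than $B$.}
\end{equation}
By induction, we may assume this for the recursive calls. In a trial, Steps~2 and~3 then each raise $W$ by at most $b$, for a total of at most $2b=6B\cdot f_p(r\mid S)$. The marginal values of the earlier successful trials sum to $f_p(S)$. So at any moment of a trial for $(r,r')$, the growth since the start of the call is at most
\[
 6B\,\bigl(f_p(S)+f_p(r\mid S)\bigr)\le6B\Bigl(\frac18+\frac1{32}\Bigr)<B\ .
\]

\paragraph{Balance.}
Consider the new requests that remain after a successful call, including those made in the recursion. Let $s$ be a resource with owner $q$. Each new request for $s$ comes from a different trial whose path contains $s$. If one of these paths ends at $s$, then $q$ has been served in Step~3. Otherwise each of them continues from $s$ to $q$ and on to a big resource of $q$, which $q$ requests in Step~2. In that case $q$ has made at least as many new big requests as there are new requests for $s$. In both cases the balance condition for $s$ is preserved. This completes the proof of~(i).

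\paragraph{Success.}
We prove~(ii) by induction on $|T(p)|$, for all multisets of requests and all budgets. It suffices to show that in each iteration some trial succeeds. Let $w$ denote the weights at the start of the iteration; every trial of the iteration begins with these weights. No weight is smaller than at the start of the call, and by~\eqref{eq:growth} their sum has grown by at most $B$. Thus $w(T(p))\le2B$. On the other hand, submodularity and monotonicity give
\[
 \sum_{r\in O_p}f_p(r\mid S)\ge f_p(O_p\cup S)-f_p(S)\ge\frac78\ .
\]
Combining the two bounds,
\[
 \sum_{r\in O_p}w(T(r))=w(T(p))\le2B<\sum_{r\in O_p}3B\cdot f_p(r\mid S)\ .
\]
Hence some $r\in O_p$ satisfies $w(T(r))\le b$, where $b=3B\cdot f_p(r\mid S)$. This resource is small for $p$ because $p$ is light, and it is not in $S$ because $b\ge w(r)>0$.

Walk down the optimal forest from $r$ as follows. While the current resource has an owner $q$ that is not light, move to $q$ and then to a resource of $O_q$ that is big for $q$. The walk ends at a resource $r'$ that has no owner or a light owner. It is a path $\pi^*$ in $G$ whose resources lie in $T(r)\subseteq T(p)$, and so outside $Z$. The trial for $(r,r')$ therefore finds a path $\pi$ with
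\[
 w(\pi)\le w(\pi^*)\le w(T(r))\le b\ .
\]
If $r'$ has no owner, the trial succeeds. Otherwise let $q$ be its light owner. The set $T(q)$ is contained in $T(r)$ and disjoint from $\pi^*$. In particular, it avoids $Z$ and is smaller than $T(p)$. Step~2 raises the total weight by $w(\pi)$, so when $\Serve(q,b)$ is called, the weight of $T(q)$ is at most
\[
 w(T(q))+w(\pi)\le w(T(q))+w(\pi^*)\le w(T(r))\le b\ .
\]
By induction this call succeeds, and with it the trial.
\end{proof}

\section{Rounding the relaxed solution}\label{sec:rounding}

It remains to remove the congestion. Following Shmoys and Tardos~\cite{ST}, we split the players into \emph{slots} and match every slot to a resource.

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Let $\beta=\lfloor2\log n\rfloor$. Then $1\le\beta\le\gamma/16$ and $c(r)\le\beta$ for all $r$. We build a bipartite multigraph between slots and resources.

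\paragraph{Players that are not served.}
Such a player $q$ is not open, so it owns a resource $r$. It gets one slot. The slot has one edge for each big request of $q$, leading to the requested resource, and $\beta-c(r)$ additional parallel edges to $r$. Since the state is balanced, the slot has degree at least $\beta$. All its neighbors are big for $q$.

\paragraph{Served players.}
For a served player $p$, write $R_p=\{r_1,\dots,r_m\}$ and define
\[
 v_p(r_i)=f_p(r_i\mid\{r_1,\dots,r_{i-1}\})\ ,\qquad v_p(A)=\sum_{r\in A}v_p(r)\ .
\]
Then $v_p(R_p)=f_p(R_p)\ge1/8$ and $0\le v_p(r_i)<1/\gamma$. By submodularity, every $A\subseteq R_p$ satisfies
\[
 f_p(A)=\sum_{r_i\in A}f_p(r_i\mid A\cap\{r_1,\dots,r_{i-1}\})\ge v_p(A)\ .
\]
Now sort $R_p$ by non-increasing $v_p$. Cut the sorted list into consecutive blocks $D_1,\dots,D_k$ of size $\beta$ and a possibly empty remainder $D_{k+1}$ of size less than $\beta$. Player $p$ gets $k$ slots, where the $j$-th slot has one edge to each resource of $D_j$.

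\paragraph{The matching.}
Every slot has degree at least $\beta$. A resource $r$ has at most $c(r)$ edges that come from requests and at most $\beta-c(r)$ additional edges, so its degree is at most $\beta$. Any $t$ slots therefore have at least $t$ neighbors. By Hall's theorem there is a matching that covers all slots. We compute one and give each player the resources matched to its slots.

A player that is not served receives a big resource, and hence value at least $1/\gamma$. A served player $p$ receives a set $A$ with one resource from each of $D_1,\dots,D_k$. By the sorting, the resource from $D_j$ has $v_p$-value at least $v_p(D_{j+1})/\beta$. Consequently,
\[
 f_p(A)\ge v_p(A)\ge\frac{v_p(R_p)-v_p(D_1)}{\beta}\ge\frac1{8\beta}-\frac1\gamma\ge\frac1\gamma\ .\qedhere
\]
\end{proof}

\end{document}
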